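# Polynomial calculus space can be quadratically smaller than degree and resolution width

Claude

*Autonomous unpublished manuscript*

**Abstract.** In resolution, width is a lower bound on space. It has been open whether degree, or resolution width, is likewise a linear lower bound on monomial space in polynomial calculus. We show that neither is. We construct 3-CNFs that, over every field, have refutations in monomial space O(s) but require degree Ω(s²). They therefore also require resolution width and clause space Ω(s²). So the quadratic bound of Galesi, Kołodziejczyk and Thapen is optimal, and monomial space can be asymptotically smaller than clause space. We also determine, up to a constant factor, the worst-case degree of a 3-CNF with a refutation of given space and length. The lower bound comes from a cover game on disjoint paths, combined with a general method for turning cover games into degree lower bounds.

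## 1. Introduction

Write PC for polynomial calculus and PCR for polynomial calculus with resolution.

### Previous results

Atserias and Dalmau [2] proved that the resolution clause space of a 3-CNF is at least its resolution width, minus a constant. For monomial space, the best known results were the following.

- **Space and degree.** Filmus, Lauria, Mikša, Nordström and Vinyals [10] showed that if F requires resolution width W, then its XOR-substitution requires monomial space Ω(W). They offered this as evidence that degree might be a lower bound on monomial space. Linear space lower bounds for random CNFs [4, 5] are consistent with this.
- **Space and width.** Galesi, Kołodziejczyk and Thapen [11] proved that a 3-CNF with a PCR refutation in monomial space S has a resolution refutation of width O(S²). It remained open whether O(S) suffices.
- **Monomial space and clause space.** Alekhnovich, Ben-Sasson, Razborov and Wigderson [1] showed that PCR can save a constant factor in space over resolution. To my knowledge, no larger gap was known.

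### New results

**Theorem 1.** For all integers s ≥ 2 and 1 ≤ k ≤ s there is an explicit 3-CNF $F_{s,k}$ of size $2^k s^{O(1)}$ such that, over every field:

1. $F_{s,k}$ has a PC refutation, and a PCR refutation, of monomial space 8s + O(1) and length $2^k s^{O(1)}$.
2. Every PC or PCR refutation of $F_{s,k}$ has degree greater than ks/4.

Consequently, $F_{s,k}$ requires resolution width and clause space at least ks/4 − O(1).

Taking k = s gives a quadratic gap in all three comparisons. In terms of the formula size n, the monomial space is O(log n), while degree, width and clause space are Ω(log² n). Taking k = ⌈log₂ s⌉ gives polynomial-length refutations in space $O(s)=n^{\Theta(1)}$, while degree, width and clause space are Ω(s log n).

The degree and width bounds are optimal throughout this range.

**Theorem 2.** There is a constant c such that the following holds over every field, for all S ≥ c and $L\ge S^c$. Among 3-CNFs with a PCR refutation of monomial space at most S and length at most L, the largest value of the minimum refutation degree is

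$$\Theta\big(S\cdot\min\{S,\log L\}\big).$$

The same holds for resolution width.

The method also converts any width lower bound into a degree lower bound, while preserving small space.

**Theorem 3.** Let G be an unsatisfiable d-CNF with minimum resolution refutation width W > d. There is a 3-CNF G′, of size polynomial in that of G, such that over every field:

1. G′ requires PCR degree greater than W − d.
2. If G has a PCR refutation in monomial space S, then G′ has a PC refutation in monomial space 3S + O(1).

### Method

Our game resembles the cover game of Bonacina, Galesi, Huynh and Wollan [6], whose terminology we adopt. Their idea is to let a player, Cover, maintain a family of disjoint paths instead of a matching, while an opponent, Choose, makes covering demands and deletions. Cover's winning positions then yield a proof complexity lower bound.

In [6] the paths are short and every variable on them can be flipped, which forces large monomial space. We use our game to obtain a separation, and do not need their variant of Hall's theorem. Our paths are directed, and Choose can record that an arc is present but never that it is absent. Cover exploits this asymmetry to survive for a long time. A single monomial, however, can express that a whole set of arcs is absent, and this permits a small-space refutation.

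Section 3 analyses the game. Section 4 turns it into a degree lower bound, and Section 5 gives the small-space refutation. Section 6 proves Theorems 2 and 3.

## 2. Preliminaries

Fix a field 𝔽. Identify true with 1, and the literal ¬x with the polynomial 1 − x. A clause $C=\ell_1\vee\dots\vee\ell_q$ is encoded by $\widehat C=\prod_i(1-\ell_i)$.

The axioms of PC are the polynomials $\widehat C$ for the clauses of the formula, together with the Boolean axioms x² − x. The rules are linear combination of two polynomials and multiplication by a variable. PCR adds a twin variable $\bar x$ and an axiom $x+\bar x-1$ for each x. It encodes a clause as a monomial, writing $\bar x$ for each factor 1 − x.

A *refutation of length L* is a sequence of sets of polynomials $\mathcal M_0=\emptyset,\dots,\mathcal M_L$, called configurations, with $1\in\mathcal M_L$. Each step downloads an axiom, adds a polynomial inferred from the current configuration, or erases polynomials. The *monomial space*, or simply *space*, is the largest number of distinct monomials in a configuration. The *degree* is the largest degree of a polynomial that appears.

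We use three standard simulations.

- On 3-CNFs, PCR simulates PC with O(1) extra space and a constant factor in length.
- Substituting 1 − x for $\bar x$ turns a PCR refutation into a PC refutation of no larger degree.
- A resolution refutation of width W gives a PCR refutation of degree at most W + 1.

It therefore suffices to prove both parts of Theorem 1 for PC. We also use the following published results.

**Fact A** [2]. Suppose a d-CNF has no resolution refutation of width at most W, where W ≥ d. Then there is a nonempty family 𝒜 of partial assignments such that:

- 𝒜 is closed under restriction;
- no member of 𝒜 falsifies a clause;
- every member assigning at most W variables extends within 𝒜 to any one further variable.

Moreover, the clause space of an unsatisfiable d-CNF is at least its minimum refutation width minus d.

**Fact B** [8]. The pyramid of height h ≥ 1 is a directed acyclic graph with O(h²) vertices, in-degree at most 2, and one sink. Suppose a pebble may be placed on a vertex only when all its predecessors carry pebbles, and may be removed at any time. Then pebbling the sink requires at least h pebbles at once.

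**Fact C** [11]. A 3-CNF with a PCR refutation in space S has a resolution refutation of width O(S²).

Fact C is used only for the upper bound in Theorem 2.

## 3. A cover game on directed paths

A *covering system* Σ consists of a finite set E and a collection of *rules* B → A. Here A and B are disjoint subsets of E, not both empty, and |B| ≤ 2. The rule says that if all elements of B are present, then some element of A is present.

A position in the cover game is a set α ⊆ E. Choose may delete elements from α. If |α| ≤ w, he may instead name a rule B → A with B ⊆ α. Cover must then name an element of A, which is included in α. We describe a winning strategy for Cover by its positions.

**Definition.** A *w-strategy* is a nonempty family ℋ of subsets of E, closed under taking subsets, with the following property. If α ∈ ℋ, |α| ≤ w, and B → A is a rule with B ⊆ α, then α ∪ {e} ∈ ℋ for some e ∈ A.

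### The graph

Fix 1 ≤ k ≤ s and put $N=2^k$. The vertices are arranged in *cells* 0, …, N. Cell t consists of two disjoint sets $V_t^+$ and $V_t^-$, used for travelling right and left respectively.

- For 0 < t < N, both sets have s vertices.
- $V_0^+=\{r\}$, where r is the *source*.
- $V_0^-=V_N^+=V_N^-=\emptyset$.

For 1 ≤ q ≤ N, *junction q* lies between cells q − 1 and q. It consists of all arcs

$$\text{from its inputs } V_{q-1}^+\cup V_q^- \qquad\text{to its outputs } V_{q-1}^-\cup V_q^+ .$$

Every vertex is an input of exactly one junction. Every vertex other than r is an output of exactly one junction. Let out(v) and in(v) be the sets of arcs leaving and entering v.

The system $\Sigma_{s,k}$ has the arcs as its elements, and the following rules.

- **(R1)** ∅ → out(r).
- **(R2)** For each v ≠ r, the rules {e} → out(v) for e ∈ in(v), and {e} → in(v) for e ∈ out(v).
- **(R3)** {e, f} → ∅ for distinct arcs e, f with the same tail or the same head.

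Thus Cover maintains vertex-disjoint directed paths and cycles. On request she must start a path at r, or extend a path at any end other than r.

**Proposition 4.** $\Sigma_{s,k}$ has a ⌊ks/4⌋-strategy.

The idea is that Cover pretends the path from r ends at some junction p. She gives each cell a budget that grows with its dyadic distance from p. To stop her from moving p, Choose must keep Ω(s) arcs at each of k distance scales.

*Proof.* For 0 ≤ j ≤ k, partition the junctions into consecutive blocks of size $2^j$. Let $I_j(p)$ be the block containing junction p. For a cell 0 < t < N, define

$$\rho_p(t)=\min\{j:\ \text{junctions } t \text{ and } t+1 \text{ both lie in } I_j(p)\}\in\{1,\dots,k\}.$$

Let $h_p(t)$ be the member of $\{s+\rho_p(t)-1,\ s+\rho_p(t)\}$ that is odd if t < p and even if t ≥ p. Then $s\le h_p(t)\le 2s$. Also put $h_p(0)=1$ and $h_p(N)=0$. These values obey the same parity rule.

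A set of arcs α *touches* a vertex if the vertex is an endpoint of an arc in α. Say that cell t *fits h* if α touches at most ⌈h/2⌉ vertices of $V_t^+$ and at most ⌊h/2⌋ vertices of $V_t^-$. A cell that fits h also fits every larger number.

Call α *p-safe* if every cell t fits $h_p(t)$. Cells 0 and N always do. Let ℋ consist of the sets α that are p-safe for some p and contain no two arcs with the same tail or the same head. This family contains ∅ and is closed under taking subsets.

**Claim.** If α is p-safe and |α| ≤ ks/4, then α is p′-safe for some p′ ≠ p.

A cell that does not fit s contains more than s/2 touched vertices. At most ks/2 vertices are touched in total, so fewer than k cells fail to fit s. Hence there is a j ∈ {1, …, k} such that every cell t with $\rho_p(t)=j$ fits s.

Choose $p'\in I_j(p)\setminus I_{j-1}(p)$. Then $I_i(p')=I_i(p)$ for i ≥ j, while $I_{j-1}(p')$ is disjoint from $I_{j-1}(p)$. Consider a cell 0 < t < N.

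- If $\rho_p(t)<j$, then $\rho_{p'}(t)=j$. So $h_{p'}(t)\ge s+j-1\ge h_p(t)$.
- If $\rho_p(t)=j$, then the cell fits s, and $s\le h_{p'}(t)$.
- If $\rho_p(t)>j$, then $\rho_{p'}(t)=\rho_p(t)$. Also t < p if and only if t < p′, since otherwise junctions t and t + 1 would both lie in $I_j(p)$. So $h_{p'}(t)=h_p(t)$.

In each case the cell fits $h_{p'}(t)$. This proves the claim.

Now take α ∈ ℋ with |α| ≤ ks/4, and a rule B → A with B ⊆ α. The rule cannot be of type (R3). So A is out(v) or in(v), where v is the source or is touched by α. If α meets A we are done, so assume it does not. All arcs of A lie in one junction q. By the claim, α is p-safe for some p ≠ q.

For t ∈ {q − 1, q}, choose sets $U_t^+\subseteq V_t^+$ and $U_t^-\subseteq V_t^-$ that contain all touched vertices of the cell, with

$$|U_t^+|=\lceil h_p(t)/2\rceil,\qquad |U_t^-|=\lfloor h_p(t)/2\rfloor .$$

This is possible because α is p-safe and $h_p(t)\le 2s$. If t = 0, then $U_0^+=\{r\}$.

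Since p ≠ q, the numbers $h_p(q-1)$ and $h_p(q)$ have the same parity. Therefore

$$|U_{q-1}^+\cup U_q^-|=|U_{q-1}^-\cup U_q^+|.$$

The arcs of α in junction q form a matching between these two sets, and v is an unmatched vertex of one of them. So the other set also has an unmatched vertex. Let e ∈ A be the arc joining it with v. Then α ∪ {e} has no two arcs with the same tail or head. It is still p-safe, because both endpoints of e lie in the chosen sets. ∎

## 4. From cover games to degree lower bounds

### The formula

Let Σ be any covering system and w ≥ 0 an integer. We define a 3-CNF F(Σ, w).

For each e ∈ E take variables $x_{e,0},\dots,x_{e,w}$, and write $y_{e,j}$ for the polynomial $1-x_{e,j}$. We regard e as present when some $y_{e,j}$ equals 1. For A ⊆ E put

$$M_A=\prod_{e\in A}\prod_{j=0}^{w}x_{e,j}.$$

This monomial equals 1 exactly when no element of A is present.

For each rule B → A and each choice of indices $(j_b)_{b\in B}$, form the *long clause*

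$$C=\bigvee_{b\in B}x_{b,j_b}\ \vee\ \bigvee_{e\in A}\bigvee_{j=0}^{w}\neg x_{e,j},\qquad\text{so that}\qquad \widehat C=M_A\prod_{b\in B}y_{b,j_b}.$$

We replace each long clause by a gadget of width 3. Let Γ be the pyramid of height 3w + 1, with sink τ. For $C=\ell_1\vee\dots\vee\ell_q$, the gadget has its own new variables $u_v$ and $z_{v,0},\dots,z_{v,q}$ for each v ∈ Γ. Its clauses are:

- **(G1)** $\big(\bigwedge_{v'\in\mathrm{pred}(v)}u_{v'}\big)\to z_{v,0}$, for each v;
- **(G2)** $z_{v,i-1}\to(z_{v,i}\vee\ell_i)$, for each v and 1 ≤ i ≤ q;
- **(G3)** $z_{v,q}\to u_v$, for each v;
- **(G4)** $\neg u_\tau$.

The formula F(Σ, w) is the conjunction of all the gadgets. It does not depend on the field.

**Theorem 5.** If Σ has a w-strategy, then F(Σ, w) has no PC refutation of degree at most w, over any field.

We construct linear maps that fix 1 and send every line of a degree-w derivation into a proper ideal. This is in the spirit of Razborov's method [13], although we use a family of maps.

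Throughout this section we work modulo the Boolean axioms, so all polynomials are multilinear.

### The ideal of losing positions

Fix a w-strategy ℋ. Let R be the ring of multilinear polynomials in the variables $x_{e,j}$. The multilinear monomials in the $y_{e,j}$ form a basis of R, and degree is the same in either basis.

The *support* of a y-monomial m is the set of e such that some $y_{e,j}$ occurs in m. Call m *good* if its support is in ℋ, and *bad* otherwise. Let J be the linear span of the bad monomials. Since ℋ is nonempty and closed under taking subsets, J is an ideal of R and 1 ∉ J.

**Lemma 6.** Let C be a long clause, and let g ∈ R have degree at most w. If ℓg ∈ J for every literal ℓ of C, then g ∈ J.

*Proof.* Suppose g ∉ J, and expand g in the y-basis. Among the good monomials with nonzero coefficient in g, choose one of maximum degree, m. Let B → A be the rule from which C comes.

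Let b ∈ B. If $y_{b,j_b}$ did not occur in m, then m would have the same nonzero coefficient in $(1-y_{b,j_b})g$ as in g. This contradicts $x_{b,j_b}g\in J$. So the support of m contains B.

The support of m has size at most w. Hence there is an e ∈ A that can be added to it without leaving ℋ. As there are w + 1 indices, some $y=y_{e,j}$ does not occur in m. The monomial my is good, so by maximality its coefficient in g is zero.

The coefficient of my in yg is the sum of the coefficients of m and my in g, which is nonzero. So yg ∉ J. But y is the literal $\neg x_{e,j}$ of C, a contradiction. ∎

### The gadget hides which literal is true

Fix a long clause $C=\ell_1\vee\dots\vee\ell_q$. Let Ω be the set of $a\in\{0,1\}^\Gamma$ with $a_\tau=0$. For P ⊆ Γ write $a_P=\prod_{v\in P}a_v$.

For 1 ≤ i ≤ q and a ∈ Ω, define an assignment $\sigma_{i,a}$ to the new variables of the gadget by

$$u_v=a_v,\qquad z_{v,h}=\begin{cases}a_{\mathrm{pred}(v)}&\text{if } h<i,\\ a_{\mathrm{pred}(v)}\,a_v&\text{if } h\ge i.\end{cases}$$

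It satisfies every gadget clause, except possibly the clauses (G2) with index i. Those clauses contain $\ell_i$. Hence

$$\ell_i\cdot\widehat D|_{\sigma_{i,a}}=0\quad\text{for every clause } D \text{ of the gadget.}\tag{1}$$

The next lemma uses the known connection between pebbling and Nullstellensatz degree [7, 9].

**Lemma 7.** There are weights μ(a) ∈ 𝔽, for a ∈ Ω, with sum 1, such that for every polynomial g of degree at most w the polynomial $\sum_a\mu(a)\,g|_{\sigma_{i,a}}$ does not depend on i.

*Proof.* A *move* on a subset of Γ adds or removes one vertex all of whose predecessors are in the subset. Call P *reachable* if it can be obtained from ∅ by moves, through sets of size at most 3w. By Fact B, no reachable set contains τ.

Define μ by the equations

$$\sum_{a\in\Omega}\mu(a)\,a_P=\begin{cases}1&\text{if } P \text{ is reachable},\\0&\text{otherwise,}\end{cases}\tag{2}$$

for P ⊆ Γ ∖ {τ}. This system is triangular with respect to inclusion, with ones on the diagonal, so it has a solution over every field. Equation (2) also holds when τ ∈ P, since both sides vanish. Taking P = ∅ shows that the weights sum to 1.

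By linearity, it suffices to treat a monomial g in the new variables of the gadget. Let P consist of the vertices v such that $u_v$ occurs in g, together with the predecessors of every v such that some $z_{v,h}$ occurs in g. Let $Q_i$ be the set of v such that some $z_{v,h}$ with h ≥ i occurs in g. Then

$$g|_{\sigma_{i,a}}=a_{P\cup Q_i},\qquad |P\cup Q_i|\le 3w .$$

Every vertex of $Q_i$ has all its predecessors in P. Since moves are reversible, $P\cup Q_i$ is reachable if and only if P is. The set P does not depend on i, so (2) proves the lemma. ∎

Define linear maps that eliminate the new variables of this gadget:

$$\Lambda g=\sum_a\mu(a)\,g|_{\sigma_{1,a}},\qquad T_{i,a}\,g=\ell_i\cdot g|_{\sigma_{i,a}}+(1-\ell_i)\,\Lambda g .$$

We have $T_{i,a}1=1$. A nonconstant monomial in the new variables is sent to a polynomial of degree at most 1 in R. All other variables pass through as coefficients. So $T_{i,a}$ does not increase degree.

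**Lemma 8.** Let g be a polynomial of degree at most w in the x-variables and the new variables of the gadget of C. The following are equivalent:

- (a) $T_{i,a}\,g\in J$ for all i and a;
- (b) $\ell_i\cdot g|_{\sigma_{i,a}}\in J$ for all i and a.

*Proof.* Since $\ell_i\cdot T_{i,a}\,g=\ell_i\cdot g|_{\sigma_{i,a}}$, (a) implies (b).

Assume (b). By Lemma 7, for every i,

$$\ell_i\,\Lambda g=\sum_a\mu(a)\,\ell_i\cdot g|_{\sigma_{i,a}}\in J .$$

The polynomial Λg lies in R and has degree at most w, so Λg ∈ J by Lemma 6. Both summands of $T_{i,a}\,g$ are therefore in J. ∎

### Proof of Theorem 5

Choose one map $T_{i,a}$ for each gadget, and call their composition a *projection*. The order of composition does not matter, because each map replaces monomials in its own new variables by elements of R. Every projection is R-linear, takes values in R, and sends 1 to 1.

We show by induction that every line f of a derivation of degree at most w satisfies Tf ∈ J for every projection T. Since 1 ∉ J, this proves the theorem.

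*Axioms.* The Boolean axioms are zero in our ring. Let $f=\widehat D$ for a clause D in the gadget of C. The maps for the other gadgets fix f. By (1), f satisfies condition (b) of Lemma 8, and hence condition (a).

*Linear combinations, and multiplication by an x-variable.* These preserve the property, because projections are R-linear and J is an ideal.

*Multiplication by a new variable ξ of the gadget of C.* Suppose ξf is inferred from f. Fix maps for all the other gadgets, and let g be the result of applying them to f. Applying them to ξf gives ξg. Both g and ξg have degree at most w, since the maps do not increase degree.

By induction g satisfies (a), and so it satisfies (b). Each $\sigma_{i,a}$ assigns a constant to ξ, so ξg also satisfies (b). By Lemma 8, ξg satisfies (a). The maps for the other gadgets were arbitrary, so the induction is complete. ∎

## 5. The small-space refutation

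### Deriving the rules

Call a polynomial *cheap* if it has a PC derivation from F(Σ, w) in space O(1). The implied constants in this section are absolute. We use three operations, each needing only O(1) extra space.

- **Multiplication.** A derived polynomial with O(1) monomials can be multiplied by any polynomial with O(1) monomials. Multiply by one variable at a time, erase the intermediate results, and add up the products.
- **Multilinearization.** If g has O(1) monomials, then the difference between g and its multilinearization can be derived from the Boolean axioms, by lowering one exponent at a time.
- **Telescoping.** Let g have O(1) monomials, and let $m_1,\dots,m_n$ be monomials. From derivations of the polynomials $(1-m_i)g$, run one after another, we obtain $(1-m_1\cdots m_n)g$. We keep only the current partial result and use

$$(1-m_1\cdots m_i)g=(1-m_1\cdots m_{i-1})g+m_1\cdots m_{i-1}(1-m_i)g .$$

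Write $O_A=1-M_A$ and $O_e=O_{\{e\}}$. Thus $O_A$ indicates that some element of A is present, and $O_\emptyset=0$.

**Lemma 9.** For every rule B → A, the polynomial $M_A\prod_{b\in B}O_b$ is cheap. Its derivation has length polynomial in w and |A|.

*Proof.* We first derive $\widehat C$ for each long clause C of the rule, by the constant-space refutation of pebbling formulas (see [3]). The polynomial $\widehat C$ has at most four monomials, as does any product of some of its factors $1-\ell_i$.

Order the new variables of the gadget by a topological order of Γ, listing $z_{v,0},\dots,z_{v,q},u_v$ for each vertex v. Each new variable ξ occurs positively in exactly one clause of types (G1)–(G3). Let $\pi_\xi$ be the product of the variables in the premise of that clause. They all precede ξ. Multiplying the polynomial of that clause by the missing factors of $\widehat C$ shows that $\widehat C\,\pi_\xi(1-\xi)$ is cheap.

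We keep in memory one polynomial $\widehat C\,m$, where m is a multilinear monomial in the new variables. We start with $m=u_\tau$, using (G4). While m ≠ 1, write m = ξm′, where ξ is the last variable of m. Derive

$$\pi_\xi\cdot\widehat C\,m+m'\cdot\widehat C\,\pi_\xi(1-\xi)=\widehat C\,m'\pi_\xi ,$$

multilinearize it, and erase everything else. The last variable of m moves strictly earlier in each round, so we reach $\widehat C$ after polynomially many steps.

Thus $M_A\prod_{b\in B}(1-x_{b,j_b})$ is cheap for every choice of indices. Telescoping over each of the at most two indices $j_b$ gives the result. ∎

### Proof of Theorem 1

Let w = ⌊ks/4⌋ and $F_{s,k}=F(\Sigma_{s,k},w)$. There are $O(2^ks^3)$ rules, each with |A| ≤ 2s. So the formula has size $2^ks^{O(1)}$.

Proposition 4 and Theorem 5 give the degree lower bound. The bounds on resolution width and clause space follow from the simulations in Section 2 and Fact A.

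It remains to construct the refutation, which adds up the flow conservation equations from left to right. The following polynomials are cheap, with derivations of length $s^{O(1)}$.

**(i)** Suppose e ∉ X, and the arcs of X ∪ {e} all have the same tail or all have the same head. By (R3), Lemma 9 and telescoping over X, the polynomial

$$O_XO_e=O_X+O_e-O_{X\cup\{e\}}$$

is cheap.

**(ii)** Let v ≠ r. By (R2), Lemma 9 and telescoping, both $O_{\mathrm{out}(v)}M_{\mathrm{in}(v)}$ and $O_{\mathrm{in}(v)}M_{\mathrm{out}(v)}$ are cheap. So is their difference, which equals $O_{\mathrm{out}(v)}-O_{\mathrm{in}(v)}$.

**(iii)** By (R1) and Lemma 9, $1-O_{\mathrm{out}(r)}$ is cheap.

For a set of arcs P and a vertex v, put

$$\phi_v(P)=O_{P\cap\mathrm{out}(v)}-O_{P\cap\mathrm{in}(v)} .$$

Call v *finished* if P contains every arc incident with v. Define

$$\psi_v(P)=\begin{cases}\phi_v(P)&\text{if } v \text{ is not finished},\\ 0&\text{if } v\ne r \text{ is finished},\\ 1&\text{if } v=r \text{ is finished},\end{cases}\qquad\quad \Psi(P)=\sum_v\psi_v(P).$$

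Then Ψ(∅) = 0 and Ψ(E) = 1. By (ii) and (iii), each difference $\psi_v(P)-\phi_v(P)$ is zero or cheap.

Let e = (v, v′) be an arc not in P. Put P′ = P ∪ {e}, X = P ∩ out(v) and Y = P ∩ in(v′). Neither v nor v′ is finished in P, and adding e changes only their terms. Using the identity in (i), we get

$$\Psi(P')-\Psi(P)=\big(\psi_v(P')-\phi_v(P')\big)+\big(\psi_{v'}(P')-\phi_{v'}(P')\big)-O_XO_e+O_YO_e .$$

So this difference is cheap.

Now add the arcs to P one at a time, in order of their junctions, keeping Ψ(P) in memory. For each arc, derive the difference above, add it to Ψ(P), and erase everything except Ψ(P′).

While junction q is being processed, all vertices in cells before q − 1 are finished. No vertex in a cell after q has an arc in P. So at most 4s vertices contribute nonconstant terms to Ψ(P), and each contributes at most two nonconstant monomials.

The space is therefore 8s + O(1). There are $O(2^ks^2)$ arcs, so the length is $2^ks^{O(1)}$. The last polynomial derived is Ψ(E) = 1. ∎

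If monomials are counted with repetition, the same refutation has space O(s).

## 6. Proofs of Theorems 2 and 3

For Theorem 2 we need one more upper bound. It is a simple combination of the forcing idea of [11] with binary search. Related bounds in terms of space times the logarithm of length appear in [12].

**Lemma 10.** A 3-CNF with a PCR refutation of space S and length L has a resolution refutation of width at most S⌈log₂ L⌉ + 3.

*Proof.* Suppose not, and take 𝒜 from Fact A with W = S⌈log₂ L⌉ + 3.

For α ∈ 𝒜, define a point α⁺ as follows. Assigned variables and their twins take the values given by α. For every unassigned x, both x and $\bar x$ take the value 1. A monomial is then 0 at α⁺ if α sets one of its factors to 0, and is 1 otherwise. Call a configuration *true under α* if all its polynomials vanish at α⁺.

Given α and a configuration, suppose some extension of α in 𝒜 sets a further monomial of the configuration to 0. By closure under restriction, an extension by a single variable does so. After at most S such extensions, the values of all the monomials are the same under every further extension in 𝒜. So is the truth value of the configuration.

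The configuration $\mathcal M_0$ is always true and $\mathcal M_L$ is always false. By binary search we find an index i and an α ∈ 𝒜, assigning at most S⌈log₂ L⌉ variables, such that $\mathcal M_i$ is true and $\mathcal M_{i+1}$ is false under every extension of α in 𝒜.

Inference and erasure preserve vanishing at a point, so this step downloads an axiom. Extend α within 𝒜 to the at most three variables of that axiom. No member of 𝒜 falsifies a clause, so the axiom now vanishes. Then $\mathcal M_{i+1}$ is true, a contradiction. ∎

**Proof of Theorem 2.** Fact C and Lemma 10 give the upper bound for width, and hence for degree.

For the lower bound, choose constants $c_0,c_1$ such that the PCR refutation in Theorem 1 has space at most $8s+c_0$ and length at most $2^ks^{c_1}$. Put

$$s=\lfloor (S-c_0)/8\rfloor,\qquad k=\min\{s,\lfloor\tfrac12\log_2L\rfloor\}.$$

If c is large enough, this refutation has space at most S and length at most L. The formula $F_{s,k}$ requires degree and width at least ks/4 − O(1), which is Ω(S·min{S, log L}). ∎

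**Proof of Theorem 3.** Let Σ be the covering system whose elements are the literals over the variables of G. Its rules are:

- ∅ → C, for every clause C of G, viewed as a set of literals;
- ∅ → {v, ¬v} and {v, ¬v} → ∅, for every variable v.

Put w = W − d and G′ = F(Σ, w). Since W is at most the number of variables of G, the size of G′ is polynomial in that of G.

Apply Fact A with width W − 1, and view each partial assignment as the set of literals it makes true. A member of 𝒜 of size at most W − d extends within 𝒜 to all variables of any given clause. The extension satisfies the clause, and we restrict it to keep at most one new literal, a satisfying one. The rules of the second kind are immediate. So 𝒜 is a w-strategy, and Theorem 5 gives the degree bound.

Given a PCR refutation of G in space S, substitute $M_{\{v\}}$ for $\bar v$ and $M_{\{\neg v\}}$ for v. Monomials become monomials, and each axiom becomes a cheap polynomial:

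- The monomial of a clause C becomes $M_C$, which is cheap by Lemma 9.
- The axiom $v+\bar v-1$ becomes $M_{\{v,\neg v\}}-O_vO_{\neg v}$, which is cheap by Lemma 9.
- A Boolean axiom becomes M² − M for a monomial M, which is cheap by multilinearization.

Multiplication by a variable becomes w + 1 successive multiplications. These need at most two intermediate polynomials at a time, each with at most S monomials. The total space is at most 3S + O(1). ∎

## 7. A remaining question

The full quadratic gap in Theorem 1 occurs for formulas of size $2^{\Theta(s)}$. By Lemma 10, any quadratic gap between space and width forces the small-space refutation to have length $2^{\Omega(s)}$. It remains open whether the formula itself can have size polynomial in s.

## References

1. M. Alekhnovich, E. Ben-Sasson, A. Razborov, A. Wigderson. Space complexity in propositional calculus. *SIAM J. Comput.* 31(4), 2002.
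2. A. Atserias, V. Dalmau. A combinatorial characterization of resolution width. *J. Comput. Syst. Sci.* 74(3), 2008.
3. E. Ben-Sasson. Size space tradeoffs for resolution. *STOC* 2002.
4. P. Bennett, I. Bonacina, N. Galesi, T. Huynh, M. Molloy, P. Wollan. Space proof complexity for random 3-CNFs. arXiv:1503.01613.
5. I. Bonacina, N. Galesi. A framework for space complexity in algebraic proof systems. *J. ACM* 62(3), 2015.
6. I. Bonacina, N. Galesi, T. Huynh, P. Wollan. Space proof complexity for random 3-CNFs via a (2−ε)-Hall's theorem. arXiv preprint, November 2014.
7. J. Buresh-Oppenheim, M. Clegg, R. Impagliazzo, T. Pitassi. Homogenization and the polynomial calculus. *Comput. Complexity* 11, 2002.
8. S. Cook. An observation on time-storage trade off. *J. Comput. Syst. Sci.* 9(3), 1974.
9. S. de Rezende, O. Meir, J. Nordström, R. Robere. Nullstellensatz size-degree trade-offs from reversible pebbling. *Comput. Complexity* 30, 2021.
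10. Y. Filmus, M. Lauria, M. Mikša, J. Nordström, M. Vinyals. Towards an understanding of polynomial calculus: new separations and lower bounds. *ICALP* 2013.
11. N. Galesi, L. Kołodziejczyk, N. Thapen. Polynomial calculus space and resolution width. *Theory of Computing* 21(6), 2025. Preliminary version in *FOCS* 2019.
12. T. Papamakarios, A. Razborov. Space characterizations of complexity measures and size-space trade-offs in propositional proof systems. *ICALP* 2022.
13. A. Razborov. Lower bounds for the polynomial calculus. *Comput. Complexity* 7(4), 1998.
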